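\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Infinitely many rational caustics]{Non-elliptic domains with infinitely many rational caustics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a smooth strictly convex planar domain, the perimeters of the simple billiard $q$-gons agree up to an error smaller than any power of $1/q$. They agree exactly if these polygons envelop a caustic, as they do in an ellipse. We prove that every such domain is a $C^\infty$ limit of real-analytic domains which have these caustics for all large $q$ in a fixed sequence of polynomial growth. If the orbits may wind several times, the periods can be prescribed, up to finitely many exceptions, to be any infinite set with $\sum q^{-\alpha}<\infty$ for some $\alpha<1/2$. At the same time the rotation numbers of the rational caustics can be made dense in a set of positive measure.
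\end{abstract}

\maketitle

Let $\Omega\subset\R^2$ be a bounded domain whose boundary is $C^\infty$ and has positive curvature. We call such domains \emph{strictly convex}. The perimeters of the periodic billiard orbits in $\Omega$ form its length spectrum. At positive times, the wave trace of the Dirichlet Laplacian can be singular only on the closure of this set \cite{AM}, and much of what is known about hearing the shape of a convex drum rests on this relation.

The most accessible orbits are the simple $q$-gons, which go around the boundary once. Write $L_q$ and $l_q$ for the largest and the smallest of their perimeters.

\begin{theorem*}[Marvizi--Melrose \cite{MM}]
As $q\to\infty$, one has $L_q-l_q=O(q^{-k})$ for every $k$, and $L_q$ has an asymptotic expansion in powers of $q^{-2}$.
\end{theorem*}

Buhovsky and Kaloshin \cite{BK} showed that the coefficients of this expansion do not determine $\Omega$. Here we study a quantity which the expansion misses, the gap $L_q-l_q$.

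A \emph{rational caustic} of rotation number $p/q$ and period $q$ is a smooth strictly convex closed curve in $\Omega$ such that every orbit tangent to it remains tangent and closes up after $q$ reflections and $p$ turns. Fractions are always in lowest terms. A rational caustic of rotation number $1/q$ forces $L_q=l_q$. Indeed, its orbits form a connected family of critical points of the perimeter, and by the twist property every other orbit turns strictly faster or strictly slower.

An ellipse has rational caustics of all rational rotation numbers in $(0,1/2)$, and the various forms of the Birkhoff conjecture say that enough caustics characterize ellipses. A domain close to an ellipse, with rational caustics of rotation number $1/q$ for all $q\geqslant3$, is an ellipse \cite{ADK,KS}; see \cite{Ko,H} for local results with other sets of rotation numbers. This is how Hezari and Zelditch \cite{HZ} hear ellipses of small eccentricity: they show that an isospectral domain has all these caustics. There are also global results. A sequence of convex caustics with rotation numbers tending to $1/2$ forces an ellipse \cite{I2}. The centrally symmetric case of the conjecture is treated in \cite{BM}, and the preprints \cite{O} treat domains in which a whole neighbourhood of the boundary is foliated by caustics.

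In the other direction, non-elliptic domains with one rational caustic were constructed in \cite{I1,BZ}, and Kaloshin and Zhang \cite{KZ} proved that such domains are dense. The coexistence of rational caustics is the subject of \cite[Question 4.7]{BMMT}, and Kaloshin and Koudjinan \cite{KK} raise the problem of creating many of them at once by perturbing an arbitrary domain. Each caustic imposes infinitely many conditions on the boundary. This leads to the question:

\medskip
\emph{Do infinitely many rational caustics force a domain to be an ellipse?}
\medskip

\noindent We show that they do not, even for analytic domains and periods of polynomial growth.

\begin{theorem}\label{thm:simple}
There is an increasing sequence of integers $q_n=O(n^{100})$ with the following property. Every strictly convex domain is a $C^\infty$ limit of real-analytic strictly convex domains, each of which has a rational caustic of rotation number $1/q_n$, and hence satisfies $L_{q_n}=l_{q_n}$, for all large $n$. Every sequence with $q_1\geqslant2$ and $q_{n+1}\geqslant q_n^3$ also has this property.
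\end{theorem}

\begin{theorem}\label{thm:periods}
Let $\mathcal Q$ be an infinite set of positive integers such that $\sum_{q\in\mathcal Q}q^{-\alpha_0}<\infty$ for some $\alpha_0<1/2$. Every strictly convex domain is a $C^\infty$ limit of real-analytic strictly convex domains $\Omega$ such that
\begin{enumerate}
\item[(i)] $\Omega$ has a rational caustic of period $q$ for all but finitely many $q\in\mathcal Q$;
\item[(ii)] the closure of the set of rotation numbers of these caustics meets $[0,y]$ in a set of measure $y-O(y^2)$ as $y\to0$.
\end{enumerate}
\end{theorem}

Ellipses form a closed nowhere dense set, so the approximating domains can be taken non-elliptic. For instance, some non-elliptic analytic domain has a rational caustic of period $n^3$ for every large $n$. We have not optimized the exponents, and we do not decide whether caustics of rotation number $1/q$ for \emph{all} large $q$ force an ellipse.

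The construction in \cite{BK} also handles infinitely many periods by successive perturbations. There each step concerns a single orbit and is supported away from the finitely many reflection points already used. We cannot do this: the orbits of a caustic reach every boundary point, and analytic perturbations have full support. Instead of separating supports, we separate complex singularities. Each caustic induces a parametrization of the boundary which extends to a complex strip. We choose the widths so that each strip sticks out of all the others along a short arc, and we correct each caustic by a Cauchy integral over its own arc.

These corrections enter a KAM iteration which treats all rotation numbers together. The other ingredients are known. We use Lazutkin's expansion \cite{La} and the Lagrangian Newton method of Levi and Moser \cite{LM}, as is done for one caustic in \cite{KZ}. The generating function is that of Bialy and Mironov \cite{BM}. Its linearity in the support function was used in a Newton scheme by Wang and Zhang \cite{WZ}.

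\section{Construction of domains with infinitely many rational caustics}

Both theorems follow from one statement. Fix $0<\alpha<1/2$ and $\tau\geqslant1$, and let $\|x\|$ be the distance from $x$ to $\Z$. We consider sets $R$ of positive rationals such that each $\omega=p/q\in R$ satisfies
\begin{equation}\label{eq:R}
\|k\omega\|\geqslant\omega k^{-\tau}\quad(0<k<q),\qquad
|\omega-\omega'|\geqslant\omega q^{-\alpha}\quad(\omega'\in R\setminus\{\omega\}).
\end{equation}
A \emph{harmonic} is a pair $(p/q,N)$, where $p/q\in R$ and $N$ is a non-zero multiple of $q$. Two harmonics $(p/q,N)$ and $(p'/q',N')$ with different rotation numbers and $q\leqslant q'$ \emph{collide} if
\[
\max(|N|,|N'|)\leqslant q^{2+6\alpha}\quad\text{and}\quad|N-N'|\leqslant q^{16\alpha}.
\]
We call $R$ \emph{sparse} if it satisfies \eqref{eq:R} and one of the following conditions:
\begin{enumerate}
\item[(A)] $|p/q-p'/q'|\geqslant\max(q,q')^{-\alpha}$ for any two distinct elements of $R$;
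\item[(B)] $\alpha=1/50$, all numerators equal $1$, and no harmonic collides with two others.
\end{enumerate}

\begin{theorem}\label{thm:general}
Given $\alpha$, $\tau$ and a non-empty $C^\infty$-open set $\mathcal O$ of strictly convex domains, there is $t>0$ with the following property. For every sparse set $R\subset(0,t)$, some real-analytic domain in $\mathcal O$ has a rational caustic of rotation number $\omega$ for each $\omega\in R$.
\end{theorem}

Theorems \ref{thm:simple} and \ref{thm:periods} are deduced from this in Section \ref{sec:arith}.

\medskip\noindent\textbf{The equation of a caustic.}
We describe a domain by its support function $h$, so that $\rho=h+h''$ is the radius of curvature. An oriented line is given by the angle of its normal and its signed distance from the origin. Reflection at angle $\delta$, at the boundary point with normal angle $\psi$, acts by
\[
\big(\psi-\delta,\ h(\psi)\cos\delta-h'(\psi)\sin\delta\big)\mapsto
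\big(\psi+\delta,\ h(\psi)\cos\delta+h'(\psi)\sin\delta\big).
\]
This is the map $(\varphi_1,-\partial_1G)\mapsto(\varphi_2,\partial_2G)$, where
\[
G(\varphi_1,\varphi_2)=2h\Big(\frac{\varphi_1+\varphi_2}2\Big)\sin\frac{\varphi_2-\varphi_1}2 .
\]
Let $\varphi(\theta)-\theta$ be $2\pi$-periodic. Let $a$ be a parameter, put $b=a^2$, and write $y_\pm(\theta)=y(\theta\pm a)$. Define
\[
\psi=\frac{\varphi_++\varphi_-}2,\qquad
\delta=\frac{\varphi_+-\varphi_-}2,\qquad
W=\frac{\sin\delta}a,\qquad
\nabla y=\frac{y_+-y_-}{2a},
\]
\[
F(h,\varphi)=\frac{\varphi'(\theta)}{a^3}\Big[\partial_2G\big(\varphi(\theta-2a),\varphi(\theta)\big)+\partial_1G\big(\varphi(\theta),\varphi(\theta+2a)\big)\Big].
\]
If $a=\pi p/q$, $\varphi'>0$ and $F(h,\varphi)=0$, then the billiard acts on the lines
\begin{equation}\label{eq:lines}
\big(\varphi(\theta),\,-\partial_1G(\varphi(\theta),\varphi(\theta+2a))\big)
\end{equation}
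by $\theta\mapsto\theta+2\pi p/q$.

We allow complex $\theta$ and $a$. Distances in $\theta$ and $\psi$ are measured on the cylinder $\C/2\pi\Z$. A function is called \emph{real} if it commutes with complex conjugation. The expression $F$ is linear in $h$, and it has three further properties.

First, the square bracket is odd in $a$, and it is the variational derivative of
\[
\int_0^{2\pi}2h(\psi)\sin\delta\,d\theta=2a\int_0^{2\pi}h-\frac{a^3}3\int_0^{2\pi}\rho(\varphi)\varphi'^3\,d\theta+O(a^5).
\]
So for analytic data $F$, like $\psi$, $W$ and $\nabla$, is holomorphic in $b$, and
\begin{equation}\label{eq:zero}
F(h,\varphi)\big|_{b=0}=\tfrac23\big(\rho(\varphi)\varphi'^3\big)'.
\end{equation}

Second, with $Y(\theta)=\varphi'(\theta)\,\partial_2G(\varphi(\theta-2a),\varphi(\theta))$ we have
\[
a^3F=2a\,(W\,h\circ\psi)'_++Y(\theta)-Y(\theta+2a).
\]
Hence $F$ always has mean zero. If $P_q$ denotes the average over the translations by multiples of $2\pi/q$, then
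\begin{equation}\label{eq:average}
P_qF=2a^{-2}\big(P_q(W\,h\circ\psi)\big)'_+\qquad\text{for }a=\pi p/q.
\end{equation}

Third, we have the Levi--Moser identity
\begin{equation}\label{eq:LM}
D_\varphi F\cdot(\varphi'v)=(vF)'+\nabla(B\nabla v),\qquad B=2\rho(\psi)W\varphi'_+\varphi'_-.
\end{equation}
To check it, vary the square bracket in the direction $\varphi'v$ and subtract $v$ times its $\theta$-derivative. Only the two terms containing $\partial_1\partial_2G=\frac12\rho(\psi)\sin\delta$ remain.

\medskip\noindent\textbf{The first approximation.}
Let $h$ be a trigonometric polynomial with $\rho>0$. Let $\lambda$ be its Lazutkin parametrization, that is, the lift of a circle diffeomorphism for which $\lambda(0)=0$ and $\rho(\lambda)\lambda'^3$ is a constant $c_0>0$. There is a unique formal solution
\begin{equation}\label{eq:series}
\varphi=\lambda+\lambda'\sum_{k\geqslant1}b^kv_k
\end{equation}
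of $F(h,\varphi)=0$ in which the $v_k$ are periodic with mean zero. Indeed, by \eqref{eq:zero} and \eqref{eq:LM}, the coefficient of $b^k$ in $F$ is $2c_0v_k''$ plus an expression in the earlier terms, and this expression has mean zero because $F$ does. Each $v_k$ is holomorphic in any strip in which $\lambda$ is. Put
\[
u=\frac{\partial_b\psi}{\partial_\theta\psi}\Big|_{b=0}=v_1+\frac{\lambda''}{2\lambda'}.
\]
This function measures how the parametrization of the boundary changes with the rotation number.

\begin{lemma}\label{lm:u}
The trigonometric polynomials $h$ for which $u$ is not constant are $C^\infty$ dense among the support functions of strictly convex domains.
\end{lemma}

The proof is in Section \ref{sec:u}. Fix such a polynomial $h_0$ whose domain lies in $\mathcal O$. Fix $\sigma>0$ so that $\lambda$ is holomorphic and $\Re\lambda'>0$ for $|\Im\theta|<3\sigma$. On the line $\Im\theta=\sigma$ the function $\Im u$ has mean zero. It does not vanish identically there, since it vanishes on $\R$ and the maximum principle would make $u$ constant. Therefore
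\begin{equation}\label{eq:signs}
\Im u\ \text{ takes both signs on the line }\Im\theta=\sigma.
\end{equation}
Set
\[
\eta=\min\Big(\alpha,\frac{1-2\alpha}4\Big),\qquad\beta=2\alpha+3\eta\leqslant1-\eta,\qquad s=\lceil33/\eta\rceil.
\]
Let $M$ be a large integer, to be chosen in terms of $\alpha$ and $\tau$ only. Let $\varphi_0(\theta,b)$ be the series \eqref{eq:series} for $h_0$, truncated after $b^M$. Finally, take $r_0>0$ small, define $t$ by $\pi^2t^2=r_0^{2\tau+8}$, and let $R\subset(0,t)$ be sparse and non-empty. All denominators in $R$ exceed $1/t$. The constants $c>0$ and those in $O(\cdot)$ depend only on $h_0,\sigma,\alpha,\tau$. So does the required smallness of $r_0$.

\medskip\noindent\textbf{Correcting many caustics at once.}
Given $0<r\leqslant r_0$, $\omega\in R$ and a function $\varphi(\theta,b)$, put $b_\omega=(\pi\omega)^2$ and
\[
S_k(\omega)=\{|\Im\theta|<\sigma-b_\omega^{1+\eta}+kr\},\qquad
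\Sigma_k(\omega)=\psi\big(S_k(\omega),b_\omega\big).
\]
The width is a strictly concave function of $b_\omega$. This is what will make each set $\Sigma_k(\omega)$ stick out of the others.

Call $\varphi$ \emph{admissible} if $\varphi-\varphi_0$ is a real smooth function on $(\C/2\pi\Z)\times\C$ of $C^{s+2}$ norm at most $2r_0$, and $\varphi(\cdot,b_\omega)$ is holomorphic on $S_{20}(\omega)$ for every $\omega\in R$. In that case, for $|\Im\theta|\leqslant2\sigma$ and $0\leqslant b\leqslant\pi^2t^2$, the function $\psi(\cdot,b)$ is $C^1$ close to $\lambda$, and $W$ is close to $\lambda'$. Since $\Re\lambda'\geqslant c$, we get
\begin{equation}\label{eq:bilip}
|W|\geqslant c,\qquad|\psi(\theta,b)-\psi(\theta',b)|\geqslant c\,|\theta-\theta'|.
\end{equation}
By the open mapping theorem, $\Sigma_k(\omega)$ contains the $cr$-neighbourhood of $\Sigma_{k-1}(\omega)$ for $1\leqslant k\leqslant20$. The next lemma is the heart of the construction.

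\begin{lemma}\label{lm:main}
Let $\varphi$ be admissible and $Q\geqslant1$. For each $\omega=p/q\in R$ with $q\leqslant Q$, let $g_\omega$ be a real holomorphic function on $S_{19}(\omega)$ with period $2\pi/q$, mean zero, and $|g_\omega'|\leqslant1$. Then there is a real holomorphic function $f$ on $\bigcup_{\omega\in R}\Sigma_{19}(\omega)$ such that
\[
P_q(W\,f\circ\psi)=g_\omega+\mathrm{const}\qquad\text{at }b=b_\omega,\ \text{ whenever }q\leqslant Q,
\]
and $f=O(Q^4/r)$ on $\bigcup_{\omega\in R}\Sigma_{18}(\omega)$.
\end{lemma}

The proof is in Section \ref{sec:main}.

\medskip\noindent\textbf{The iteration.}
At step $m\geqslant0$ we use
\[
r=2^{-m}r_0,\qquad Q=r^{-2},\qquad\varepsilon=r^{2\tau+8},\qquad D(\omega)=\{b\in\C:|b-b_\omega|<\varepsilon\}.
\]
We construct $h=h_m$ and $\varphi=\varphi_m$ with the following properties.
\begin{enumerate}
\item[(a)] The function $\varphi$ is admissible, $\|\varphi-\varphi_0\|_{C^{s+2}}\leqslant2(r_0-r)$, and $\varphi$ is holomorphic on each $S_{20}(\omega)\times D(\omega)$.
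\item[(b)] The function $h$ is real and holomorphic on $\bigcup_\omega\Sigma_{20}(\omega)$. There $h-h_0$ and its first two derivatives are bounded by $2(r_0-r)$.
\item[(c)] For $\omega=p/q\in R$, the bound $|F(h,\varphi)|\leqslant r^M$ holds on $S_{19}(\omega)\times\{b_\omega\}$ if $q\leqslant Q$, and on $S_{19}(\omega)\times D(\omega)$ if $q>Q$.
\end{enumerate}
These hold for $m=0$, because then $F=O(|b|^M)$ and $|b|\leqslant2r_0^{2\tau+8}$. Assume that they hold for some $m$. The letter $\kappa$ will denote exponents which may grow from line to line. They depend on $\alpha$ and $\tau$, but not on $M$.

For $b\in D(\omega)$ we choose the square root with $|a-\pi\omega|\leqslant\sqrt\varepsilon\leqslant r^5$. Let $1\leqslant k\leqslant20$, let $f$ be holomorphic on $\Sigma_k(\omega)$, and let $w$ be holomorphic on $S_k(\omega)$ with $|w|\leqslant r^2$. Then
\begin{equation}\label{eq:bound}
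\sup_{S_{k-1}(\omega)}|F(f,\varphi+w)|\leqslant r^{-8}\sup_{\Sigma_k(\omega)}|f|.
\end{equation}
Indeed, $f$ and $f'$ are evaluated at distance $O(r^2)$ from $\Sigma_{k-1}(\omega)$, so $a^3F=O(r^{-1}\sup|f|)$. This proves \eqref{eq:bound} if $|a|\geqslant r^2$. If $|a|<r^2$, freeze the function $\varphi(\cdot,b)+w$ and let $a$ vary in the disc $|a|\leqslant r^2$. The same bound on $a^3F$ holds there, and the maximum principle gives \eqref{eq:bound}.

\smallskip
\emph{Changing the domain.} For $q\leqslant Q$ let $g_\omega$ be the mean-zero part of $-P_q(W\,h\circ\psi)$. By \eqref{eq:average} and (c), $|g_\omega'|\leqslant r^M$. Lemma \ref{lm:main} gives a function $f$ with $|f|\leqslant r^{M-\kappa}$ on every $\Sigma_{18}(\omega)$. The same bound holds for $f'$ and $f''$ on every $\Sigma_{17}(\omega)$. Put
\[
h_{m+1}=h+f,\qquad F_*=F(h+f,\varphi).
\]
For the values of $b$ in (c), \eqref{eq:bound} gives $|F_*|\leqslant r^{M-\kappa}$ on $S_{17}(\omega)$. Let $P=P_q$ if $q\leqslant Q$, and let $P$ be the mean value if $q>Q$. In both cases $PF_*=0$; in the first case this follows from \eqref{eq:average} and the choice of $f$.

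\smallskip
\emph{Changing the parametrizations.} The operator $\nabla$ multiplies $e^{ik\theta}$ by $i\sin(ka)/a$. Consider the frequencies $|k|\leqslant Q$ annihilated by $P$. If $q\leqslant Q$, the multiplier has modulus at least $1/Q$. If $q>Q$, its modulus at $b_\omega$ is at least $\frac2\pi Q^{-\tau}$ by \eqref{eq:R}, and it varies by $O(Q^3\varepsilon)=O(Q^{-\tau-1})$ on $D(\omega)$.

Let $T$ divide these Fourier modes by the multiplier and discard all other modes. In the supremum norm on $S_{17}(\omega)$, the norm of $T$ is at most $r^{-\kappa}$. Since $Qr=1/r$,
\[
\nabla Ty=y-Py+O\Big(r^{-1}e^{-1/r}\sup_{S_{17}(\omega)}|y|\Big)\qquad\text{on }S_{16}(\omega).
\]
By (a) and (b), $B=2c_0+O(r_0)$, so we may set
\[
w_1=-TF_*,\qquad w_2=-\frac{P(w_1/B)}{P(1/B)},\qquad v=T\Big(\frac{w_1+w_2}B\Big),\qquad w=\varphi'v.
\]
Then $|v|,|w|\leqslant r^{M-\kappa}$ on $S_{17}(\omega)$. Note that $\nabla w_2=0$ and $P((w_1+w_2)/B)=0$. Also, $\nabla y$ is the average of $y'$ over the segment $[\theta-a,\theta+a]$, so it obeys Cauchy estimates. It follows that
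\[
|\nabla(B\nabla v)+F_*|\leqslant r^{-\kappa}e^{-1/r}\qquad\text{on }S_{15}(\omega).
\]
By \eqref{eq:bound} and Cauchy estimates in $w$,
\[
|F(h+f,\varphi+w)-F_*-D_\varphi F(h,\varphi)\cdot w|\leqslant r^{2M-\kappa}\qquad\text{on }S_{16}(\omega).
\]
The term $(vF)'$ in \eqref{eq:LM} obeys the same bound. Thus
\begin{equation}\label{eq:quadratic}
|F(h+f,\varphi+w)|\leqslant r^{2M-\kappa}\qquad\text{on }S_{15}(\omega),
\end{equation}
for the values of $b$ in (c).

\smallskip
\emph{Assembling the corrections.} If $q\leqslant Q$, then \eqref{eq:R} gives $|b_\omega-b_{\omega'}|\geqslant Q^{-3}>2\varepsilon$ for all $\omega'\ne\omega$. So $D(\omega)$ meets no other disc, and we extend $w$ to it independently of $b$. On the remaining discs $w$ is given by one formula, holomorphic in $b$, so the definitions agree on overlaps. We obtain a real holomorphic function $w$ on $\bigcup_\omega S_{17}(\omega)\times D(\omega)$.

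The set on which holomorphy is required at the next step is
\[
\bigcup_\omega S_{10}(\omega)\times\{|b-b_\omega|<2^{-2\tau-8}\varepsilon\}.
\]
Multiply $w$ by a real cutoff which equals $1$ on this set, is supported in its $\varepsilon/2$-neighbourhood, and has derivatives of order $l$ of size $O(\varepsilon^{-l})$ for $l\leqslant s+2$. The product has $C^{s+2}$ norm at most $r^{M-\kappa}$. Add it to $\varphi$ to obtain $\varphi_{m+1}$.

Now choose $M\geqslant2\kappa+2$. All corrections are then at most $r^2$, and each new set $\Sigma_{20}(\omega)$ lies in the old $\Sigma_{17}(\omega)$. This gives (a) and (b) at step $m+1$. Since $r^{2M-\kappa}\leqslant(r/2)^M$, \eqref{eq:quadratic} gives (c).

\smallskip
\emph{The limit.} By \eqref{eq:bilip}, all the sets $\Sigma_{20}(\omega)$ contain a fixed strip around $\R$, independent of $m$ and $r_0$. There $h_m$ converges uniformly to a real holomorphic function $h$ with $|h-h_0|\leqslant2r_0$. For small $r_0$, this is the support function of an analytic domain in $\mathcal O$.

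The functions $\varphi_m$ converge in $C^{s+2}$ to a function $\varphi$. For real $\theta$ and every $b=b_\omega$, it satisfies $\varphi'\geqslant c$ and $F(h,\varphi)=0$. The second coordinate of the line \eqref{eq:lines}, as a function of the first, equals $h+O(a)$ in $C^2$. It is smaller than $h$, because the line crosses the domain. So it is the support function of a strictly convex curve inside the domain, and this curve is a rational caustic of rotation number $\omega$. This proves Theorem \ref{thm:general}, given the two lemmas. \qed

\subsection{A proof of Lemma \ref{lm:main}}\label{sec:main}

In this proof $a$ and $b$ are real, and $\partial_\theta$ is the derivative in the real direction. The functions $\psi$ and $W$ are even in $a$, and their derivatives in $(\theta,a)$ are bounded up to orders $s+2$ and $s+1$ respectively. An even function with $2l$ bounded derivatives in $a$ has $l$ bounded derivatives in $b$. So, as functions of $(\theta,b)$, $\psi$ is bounded in $C^2$, while $W$ and $\partial_\theta^l\psi$ for $l\leqslant s$ are uniformly Lipschitz. Likewise
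\[
u_\varphi=\partial_b\psi/\partial_\theta\psi
\]
is uniformly Lipschitz in $\theta$ and equals $u+O(r_0)$.

\medskip\noindent\textbf{Step 1: each strip has an arc of its own.}
Fix $\omega=p/q\in R$ and put $b=b_\omega$. By \eqref{eq:signs}, there is a point on the upper boundary of $S_{19}(\omega)$ at which
\[
\Im u_\varphi(\theta,b)=(1+\eta)b^\eta.
\]
Let $I(\omega)$ be the closed interval of length $q^{-\beta}$ centred at its real part. Define a pair of conjugate arcs by
\[
\Gamma(\omega)=\{\psi(\theta,b):\theta\in\partial S_{19}(\omega),\ \Re\theta\in I(\omega)\}.
\]
We claim that for every other $\omega'\in R$, with $\bar\omega=\max(\omega,\omega')$,
\begin{equation}\label{eq:gap}
\dist\big(\Gamma(\omega),\Sigma_{19}(\omega')\big)\geqslant c\,\bar\omega^{2\eta}|\omega-\omega'|^2.
\end{equation}

By symmetry it suffices to consider the upper arc. Let $\theta$ correspond to a point of it, and put $b'=b_{\omega'}$ and $\tilde\theta=\theta+(b-b')u_\varphi(\theta,b)$. Since $\psi(\cdot,b)$ is holomorphic near $\theta$, Taylor's formula gives
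\begin{equation}\label{eq:taylor}
\psi(\tilde\theta,b')=\psi(\theta,b)+O\big((b-b')^2\big).
\end{equation}
The height of $\tilde\theta$ above the upper boundary of $S_{19}(\omega')$ is
\[
\Big[b'^{\,1+\eta}-b^{1+\eta}-(1+\eta)b^\eta(b'-b)\Big]+O\big(q^{-\beta}|b-b'|\big).
\]
Now $|b-b'|$ is comparable to $\bar\omega|\omega-\omega'|$. By convexity, the bracket is at least
\[
c\,\bar\omega^{2\eta-2}(b-b')^2\geqslant c\,\bar\omega^{2\eta}|\omega-\omega'|^2.
\]
By \eqref{eq:R} we have $|\omega-\omega'|\geqslant\frac12\bar\omega q^{-\alpha}$, and also $\bar\omega\geqslant1/q$. Hence the ratio of the error term to the bracket is $O(q^{\alpha+2\eta-\beta})$, which is small. The ratio of the error in \eqref{eq:taylor} to the bracket is $O(\bar\omega^{2-2\eta})$, which is also small. Now \eqref{eq:gap} follows from \eqref{eq:bilip}, applied to $\psi(\cdot,b')$.

\medskip\noindent\textbf{Step 2: Cauchy integrals over the arcs.}
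Number the fractions $\omega_j=p_j/q_j\in R$ with $q_j\leqslant Q$. Write $\psi_j,W_j,I_j,\Gamma_j$ for the corresponding objects, and put $S_j=S_{19}(\omega_j)=\{|\Im\theta|<\sigma_j\}$. Consider collections $g=(g_j)$ of the form
\[
g_j(\theta)=\sum_{N\in q_j\Z\setminus\{0\}}g_{j,N}\,e^{iN\theta-|N|\sigma_j},\qquad\|g\|=\sum_{j,N}|g_{j,N}|<\infty.
\]
By the Parseval and Cauchy--Schwarz inequalities, the data of the lemma have norm $O(Q^2)$.

Choose smooth $2\pi$-periodic functions $\chi_j\geqslant0$, supported in $I_j$ modulo $2\pi$, such that
\[
P_{q_j}\chi_j=1,\qquad\int_0^{2\pi}|\chi_j^{(l)}|=O(q_j^{\beta l})\quad(l\leqslant s).
\]
To do this, convolve $q_j\mathbf 1_{[0,2\pi/q_j]}$ with a bump of integral $1$ and width $q_j^{-\beta}/2$. Note that $\int\chi_j=2\pi$. Define
\[
\mathcal Cg(z)=\sum_j\frac1{2\pi i}\int_{\partial S_j}\chi_j(\Re\theta)\,g_j(\theta)\,\frac{\psi_j'(\theta)}{2W_j(\theta)}\cot\frac{\psi_j(\theta)-z}2\,d\theta.
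\]
This function is holomorphic off $\Gamma=\bigcup\Gamma_j$, and it is real if $g$ is. By \eqref{eq:bilip} and \eqref{eq:gap}, $\Gamma$ misses $\Sigma_{19}(\omega)$ for every $\omega\in R$. Hence $\mathcal Cg=O(\|g\|/r)$ on every $\Sigma_{18}(\omega)$.

Let $Ag$ be the collection of the mean-zero parts of $P_{q_j}(W_j\,\mathcal Cg\circ\psi_j)$. The operator $A$ commutes with conjugation. So it remains to show that $A$ is invertible with $\|A^{-1}\|=O(Q^2)$; then $f=\mathcal CA^{-1}g$ proves the lemma.

Since $g_j$ has period $2\pi/q_j$ and $P_{q_j}\chi_j=1$, Cauchy's formula shows that $P_{q_j}$ maps the function
\[
\theta'\mapsto\frac1{2\pi i}\int_{\partial S_j}\chi_j(\Re\theta)\,g_j(\theta)\,\frac12\cot\frac{\theta-\theta'}2\,d\theta
\]
exactly to $g_j$. Therefore $A=\mathrm{Id}+K$, where the entry of $K$ from the harmonic $(\omega_j,N)$ to the harmonic $(\omega_n,N')$ is
\begin{equation}\label{eq:entry}
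\frac1{4\pi^2i}\iint\chi_j(\Re\theta)\,e^{iN\theta-|N|\sigma_j}\,k_{nj}(\theta,\theta')\,e^{-iN'\theta'+|N'|\sigma_n}\,d\theta\,d\theta'.
\end{equation}
Here $\theta\in\partial S_j$, and $\theta'$ runs over the boundary line of $S_n$ on which the last exponential has modulus $1$. For $n\ne j$ the kernel is
\[
k_{nj}(\theta,\theta')=\frac{W_n(\theta')\,\psi_j'(\theta)}{2W_j(\theta)}\cot\frac{\psi_j(\theta)-\psi_n(\theta')}2.
\]
For $n=j$ we subtract $\frac12\cot\frac{\theta-\theta'}2$ from this expression. The poles cancel, and by \eqref{eq:bilip} the kernel $k_{jj}$ has bounded derivatives up to order $s$.

\medskip\noindent\textbf{Step 3: the small entries.}
Put $X=\max(|N|,|N'|)\geqslant\max(q_j,q_n)$. We claim that the entry \eqref{eq:entry} is $O(X^{-10})$, except for colliding harmonics in case (B).

Let $d=q_j^{-\beta}$ if $n=j$. Otherwise let $d$ be the smaller of $q_j^{-\beta}$ and $\dist(\Gamma_j,\Sigma_{19}(\omega_n))$. Integrate by parts $s$ times in the variable which carries the larger frequency. The entry is then $O(d^{-1}(dX)^{-s})$, and this is $O(X^{-10})$ provided that
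\begin{equation}\label{eq:d}
d\geqslant X^{-1+\eta/3}.
\end{equation}
Since $\beta\leqslant1-\eta$, \eqref{eq:d} holds for $n=j$. In case (A) it always holds, because the distance in \eqref{eq:gap} is at least $cX^{-2\eta-2\alpha}\geqslant X^{-\beta}$.

Consider case (B), in which $\eta=\alpha$ and $\beta=5\alpha$. Let $n\ne j$ and $q=\min(q_j,q_n)$. By \eqref{eq:R} and \eqref{eq:gap},
\begin{equation}\label{eq:gapB}
\dist(\Gamma_j,\Sigma_{19}(\omega_n))\geqslant q^{-2-5\alpha},\qquad|b_{\omega_j}-b_{\omega_n}|=O(q^{-2}).
\end{equation}
If $X>q^{2+6\alpha}$, this gives \eqref{eq:d} again.

Suppose that $X\leqslant q^{2+6\alpha}$ and $|N-N'|>q^{16\alpha}$. We integrate by parts with $\partial=\partial_\theta+\partial_{\theta'}$ instead. For $Z=\psi_j(\theta)-\psi_n(\theta')$ and $1\leqslant l\leqslant s$, \eqref{eq:bilip} and \eqref{eq:gapB} give
\[
\partial^lZ=O\big(|\theta-\theta'|+q^{-2}\big)=O\big(|Z|+q^{-2}\big)=O\big(q^{5\alpha}|Z|\big).
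\]
Thus $\partial^lk_{nj}=O(q^{3+5\alpha l})$. Each derivative of $\chi_j$ costs a factor $q_j^{5\alpha}\leqslant q^{15\alpha}$. So the entry is $O(q^{3-\alpha s})=O(q^{-30})=O(X^{-10})$, and the claim is proved.

\medskip\noindent\textbf{Step 4: colliding harmonics.}
In case (B), we claim that an entry between colliding harmonics has modulus at most $1-q^{-2}$, with $q$ as above.

The integers $N$ and $N'$ have the same sign, and by symmetry we take them positive. Then $\theta'$ runs over the lower boundary of $S_n$. The upper boundary of $S_j$ contributes $O(e^{-cq})$, so let $\theta$ lie on the lower one, with $\Re\theta\in I_j$.

Replace $\psi_n-\mathrm{id}$ and $W_n$ by their Fourier sums over the frequencies $|k|\leqslant q^{1/2}$, and call the resulting functions $\tilde\psi$ and $\tilde W$. On $\overline{S_n}$ they differ from $\psi_n$ and $W_n$ by $O(q^{-10})$ in $C^1$. By \eqref{eq:gapB}, this changes the kernel by $O(q^{-2})$. On the strip $|\Im\theta'|\leqslant\sigma_n+q^{-1/2}$, the new functions are holomorphic with bounded first and second derivatives, and $\Re\tilde\psi'\geqslant c$.

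By \eqref{eq:gapB}, the equation $\tilde\psi(\theta^*)=\psi_j(\theta)$ has exactly one solution in this strip. It satisfies $\theta^*=\theta+O(q^{-2})$, and it lies at least $cq^{-2-5\alpha}$ below $S_n$. Move the line of integration in $\theta'$ down by $q^{-1/2}$. Since $N'\geqslant q$, the integral over the new line is $O(q\,e^{-\sqrt q})$. The residue at $\theta^*$ has modulus at most
\[
\left|\frac{\tilde W(\theta^*)\,\psi_j'(\theta)}{W_j(\theta)\,\tilde\psi'(\theta^*)}\right|\exp\big(-cN'q^{-2-5\alpha}\big)
\leqslant\big(1+O(q^{-2})\big)\exp\big(-cq^{-1-5\alpha}\big).
\]
As $\chi_j\geqslant0$ and $\int\chi_j=2\pi$, the entry has modulus at most
\[
\exp(-cq^{-1-5\alpha})+O(q^{-2})\leqslant1-q^{-2}.
\]

\medskip\noindent\textbf{Step 5: inversion.}
Write $K=K_0+K_1$, where $K_0$ consists of the entries of Step 4, and $K_0=0$ in case (A). In case (B) no harmonic collides with two others. So $\mathrm{Id}+K_0$ is a direct sum of blocks $(1)$ and
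\[
\begin{pmatrix}1&x\\y&1\end{pmatrix},\qquad|x|,|y|\leqslant1-q^{-2}.
\]
The inverse of such a block has norm at most $2q^2$, and $q$ exceeds neither $Q$ nor the modulus of either frequency involved.

At most $|N'|$ harmonics have frequency $N'$, and always $|N'|>1/t$. Summing over a column and using Step 3, we get
\[
\|(\mathrm{Id}+K_0)^{-1}K_1\|=O\Big(\sum_{|N'|>1/t}|N'|\cdot|N'|^2\cdot|N'|^{-10}\Big),
\]
which is at most $1/2$ for small $r_0$. Hence $A$ is invertible and $\|A^{-1}\|\leqslant4Q^2$. \qed

\subsection{A proof of Lemma \ref{lm:u}}\label{sec:u}

It suffices to approximate a trigonometric polynomial $h$ with $\rho>0$ which has a non-zero Fourier coefficient $\hat h_k$ for some $k\geqslant2$. For $0\leqslant x\leqslant1$, the function $1+x(h-1)$ is the support function of a strictly convex domain. The corresponding function $u_x(\theta)$ is analytic in $(x,\theta)$. At $x=0$ we have $\varphi=\psi=\theta$ and $u_0=0$.

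Differentiate the formal identity $F=0$ at $x=0$, and denote this derivative by a dot. By \eqref{eq:LM}, the $k$-th Fourier coefficient of $\dot\varphi$ satisfies
\[
-2\sin a\,\sin^2(ka)\,\dot\varphi_k+2i\big(k\sin a\cos ka-\cos a\sin ka\big)\hat h_k=0.
\]
Therefore
\begin{align*}
\dot\psi_k=\cos(ka)\,\dot\varphi_k&=i\cot(ka)\,\big(k\cot ka-\cot a\big)\hat h_k\\
&=i\Big(-\frac{k^2-1}{3k}+\frac{(k^2-1)(4k^2-1)}{45k}\,b+O(b^2)\Big)\hat h_k.
\end{align*}
The coefficient of $b$ is the $k$-th Fourier coefficient of $\dot u$, and it is not zero. By analyticity, the $k$-th Fourier coefficient of $u_x$ vanishes for only finitely many $x\in[0,1]$. Take any other $x$ close to $1$. \qed

\subsection{Proofs of Theorems \ref{thm:simple} and \ref{thm:periods}}\label{sec:arith}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
Subsets of sparse sets are sparse. So by Theorem \ref{thm:general} it suffices to show that $\{1/q_n\}$ is sparse after finitely many terms are removed. The first condition in \eqref{eq:R} holds for all fractions $1/q$, with $\tau=1$.

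If $q_{n+1}\geqslant q_n^3$, take $\alpha=2/5$. For large terms $q<q'$ we have
\[
\frac1q-\frac1{q'}\geqslant\frac1{2q}\geqslant\max\big(q^{-1-\alpha},\,q'^{-\alpha}\big),
\]
which gives \eqref{eq:R} and (A).

To obtain polynomial growth, take $\alpha=1/50$. Let $X$ run through the large powers of $2$ in increasing order. For each $X$ we select $\lfloor X^{\alpha/2}\rfloor$ primes in $(X,2X]$, one at a time. At any moment $O(X^{\alpha/2})$ primes have been selected. Put $H=4X^{16\alpha}$. We exclude a candidate in two cases:
\begin{enumerate}
\item it lies within $4X^{1-\alpha}$ of a selected prime;
\item it divides a positive integer lying within $H$ of some $kq$, where $q<q'$ are selected primes, $0<kq\leqslant2q^{2+6\alpha}$, and $kq$ is within $H$ of a multiple of $q'$.
\end{enumerate}
The first rule excludes $O(X^{1-\alpha/2})$ candidates. In the second rule there are $O(X^\alpha)$ pairs $q<q'$. For each pair, $k$ lies in one of $O(H)$ residue classes modulo $q'$, so it takes $O(HX^{6\alpha})$ values. Each value yields $O(H)$ integers below $X^3$, and each of these has at most two prime factors above $X$. Thus the second rule excludes $O(X^{39\alpha})$ candidates. The interval contains at least $cX/\log X$ primes, so the selection is always possible. Listed in increasing order, the selected primes satisfy $q_n=O(n^{2/\alpha})=O(n^{100})$.

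By the first rule, selected primes $q<q'$ satisfy $q'-q\geqslant2q'^{1-\alpha}$. Considering the cases $q'\leqslant2q$ and $q'>2q$ separately, we get $1/q-1/q'\geqslant q^{-1-\alpha}$. So \eqref{eq:R} holds.

Suppose that a harmonic with frequency $N>0$ collides with two others; negative frequencies are symmetric. The three primes involved are distinct, because two different multiples of a large $q$ cannot both lie within $q^{16\alpha}$ of $N$. Let $q_*$ be the smallest of the three primes. Then $N\leqslant q_*^{2+6\alpha}$, and all three frequencies lie in $(0,2N]$. They also lie within $H$ of one another, where $H$ refers to the moment at which the last of the three primes was selected. That prime was therefore excluded by the second rule, a contradiction. So (B) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:periods}]
Choose $\alpha\in(\alpha_0,1/2)$, and put $\gamma=(\alpha-\alpha_0)/2$ and $\tau=9/\alpha$. By Theorem \ref{thm:general} it suffices to construct, for each small $t$, a sparse set $R\subset(0,t)$ whose denominators and closure are as in (i) and (ii). Let
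\[
\mathcal D=\{x\in(0,t/2):\|kx\|\geqslant xk^{-2}\text{ for all }k\geqslant1\}.
\]
If $x<y\leqslant t/2$ violates this condition, then $|kx-l|<yk^{-2}$ for some integer $l$ with $1\leqslant l\leqslant2ky$. So $(0,y)\setminus\mathcal D$ has measure at most $\sum_{k\geqslant1/(2y)}4y^2k^{-2}=O(y^3)$.

Let $q$ be large, and let $x\in\mathcal D$ with $x\geqslant q^{-\gamma}$. There is a fraction $\omega=p/q$ in lowest terms with $|\omega-x|\leqslant q^{-\alpha}$. Indeed, let $\nu=O(q^{1/10})$ be the number of divisors of $q$. By inclusion and exclusion, an interval of length $q^{1/2}$ contains at least $q^{1/2}/\nu-\nu>0$ integers prime to $q$.

This fraction satisfies the first condition in \eqref{eq:R}. For $k=1$ the condition is trivial. For $2\leqslant k\leqslant q^{1/\tau}$,
\[
\|k\omega\|\geqslant xk^{-2}-kq^{-\alpha}\geqslant\tfrac12xk^{-2}\geqslant\omega k^{-\tau}.
\]
For $q^{1/\tau}<k<q$ we have $\|k\omega\|\geqslant1/q\geqslant k^{-\tau}$.

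Now list the sufficiently large elements of $\mathcal Q$ as $q_1<q_2<\cdots$. Let $O_1,O_2,\dots$ be a list of the open intervals with rational endpoints, in which each occurs infinitely often. Suppose that $\omega_j$ has been chosen for $j<n$, and let $J_j$ be the $2q_j^{-\alpha}$-neighbourhood of $\omega_j$. Choose
\[
x_n\in\mathcal D\setminus\bigcup_{j<n}J_j,\qquad x_n\geqslant q_n^{-\gamma},
\]
taking $x_n\in O_n$ whenever this is possible. Then choose $\omega_n=p_n/q_n$ near $x_n$ as above.

If $J_j$ meets $(0,y)$, then $q_j^{-\gamma}\leqslant2y$, and so $q_j^{-\alpha}\leqslant4y^2q_j^{-\alpha_0}$. Hence the intervals $J_j$ cover a part of $(0,y)$ of measure $O(y^2)$, with a constant independent of $t$. In particular, a point $x_n$ always exists if $t$ is small and $q_1^{-\gamma}<t/4$.

For $j<n$ we have $|\omega_n-\omega_j|\geqslant q_j^{-\alpha}$. Thus $R=\{\omega_n\}\subset(0,t)$ satisfies \eqref{eq:R} and (A), and its denominators are as in (i).

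Finally, let $x\in\mathcal D\setminus\bigcup_jJ_j$. This point is an allowed choice at every late step. So each rational interval containing $x$ contains $x_n$ for infinitely many $n$, and $x$ lies in the closure of $R$. Such points fill $(0,y)$ up to measure $O(y^2)$, which gives (ii).
\end{proof}

\end{document}
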